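\documentclass[11pt]{llncs}
\usepackage{amsmath,amssymb}
\usepackage{times}

\def\PNP{P${}={}$NP}
\newcommand{\sd}{\mathbin{\triangle}}
\let\oldendproof\endproof
\def\endproof{\qed\oldendproof}

\begin{document}

\title{The Tradeoff Between Tours and Independent Sets,\\
and an $(11/10+\delta)$-Approximation for $(1,2)$-TSP}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Eppstein showed that every graph efficiently yields either a $(1+\epsilon)$-approximate $(1,2)$-TSP tour or a $1/\epsilon$-approximate maximum independent set. We reduce the second ratio to $1/(4\epsilon)$, and prove that this is optimal up to a constant factor: unless \PNP, no polynomial-time algorithm achieves $1/(900\epsilon)-1$. For fixed $\epsilon>1/10$ we show that the independent set is never needed. That is, for every $\delta>0$ we approximate $(1,2)$-TSP in polynomial time to within $11/10+\delta$, improving the ratio $8/7$ obtained by Berman and Karpinski in 2006. The same algorithm raises the approximation ratio for maximum path cover from $6/7$ to $9/10-\delta$.
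\end{abstract}

\section{Introduction}

An undirected graph $G$ with $n\ge 3$ vertices is an instance of two classical problems at once. One asks for a largest independent set, whose size we denote by $\alpha$. The other, the $(1,2)$-Traveling Salesman Problem, asks for a shortest tour (a cyclic ordering of the vertices) when a step between adjacent vertices has length one and any other step has length two. We denote the optimal length by $L^*$. Neither problem has a polynomial-time approximation scheme unless \PNP. Eppstein~\cite{Epp} observed, however, that the two cannot be at their hardest on the same graph. Define an \emph{$(\epsilon,\rho)$-algorithm} to be a polynomial-time algorithm that returns either a tour of length at most $(1+\epsilon)L^*$ or an independent set of size at least $\alpha/\rho$. Using the leaves of a depth-first search forest, he gave a linear-time $(\epsilon,1/\epsilon)$-algorithm for every $\epsilon>0$.

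How good is this tradeoff? The lower bounds for the separate problems do not say. They would be consistent even with an algorithm that always solves one of the two problems almost exactly. In this paper we improve the tradeoff and determine its order of growth: the best possible $\rho$ is $\Theta(1/\epsilon)$ as $\epsilon\to0$, unless \PNP. We also move the point at which the tradeoff ends, beyond which a good tour can always be found. This point is the approximation ratio of $(1,2)$-TSP itself, for which the best bound had been unchanged for twenty years.

\subsection{New Results}

A \emph{path cover} is a partition of the vertices of $G$ into paths, with single vertices allowed as paths. A cover by $p$ paths has $n-p$ edges and gives a tour of length at most $n+p$. By constructing a cover in which few paths induce cliques, we prove:

\medskip\noindent
\textbf{A better paired approximation.}
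In polynomial time we can find a tour of length $L$ and an independent set of size $I$ with $L-L^*\le I/2$. This gives an $(\epsilon,1/(4\epsilon))$-algorithm in which $\epsilon$ may be part of the input. It uses matchings, and unlike Eppstein's algorithm it does not run in linear time.

\medskip\noindent
By rearranging the ends of short paths, we prove:

\medskip\noindent
\textbf{$(1,2)$-TSP and maximum path cover.}
For each fixed $\delta>0$, local search finds in polynomial time a path cover with at least $9/10-\delta$ times the maximum number of edges, and a tour of length at most $(11/10+\delta)L^*$. The algorithm is simple, but our bound on the exponent of its running time is doubly exponential in $1/\delta$.

\medskip\noindent
In the other direction, we prove:

\medskip\noindent
\textbf{Optimality of the tradeoff.}
Unless \PNP, there is no $(\epsilon,\rho)$-algorithm for constants $\epsilon>0$ and $1\le\rho\le 1/(900\epsilon)-1$. For $\epsilon=n^{-c}$ with $0<c<1$, there is none with $\rho=n^{c'}$ for any $c'<c$. We do not determine the exact coefficient of $1/\epsilon$, which remains between $1/900$ and $1/4$.

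\subsection{Related Work}

\noindent
\textbf{Paired approximation.}
We know of no earlier improvement to the tradeoff of~\cite{Epp}, and of no lower bound for it. The closest subsequent work is by Fomin et al.~\cite{Fom}. In time that is fixed-parameter tractable in $k$, they find either a cover with the fewest possible paths, or a cover by $p$ paths together with an independent set of size $p+k$. The procedure in Theorem~\ref{thm:half} that extracts two independent vertices from each path not inducing a clique appears in their work. What we add is a cover in which few paths induce cliques.

\medskip\noindent
\textbf{$(1,2)$-TSP.}
Papadimitriou and Yannakakis~\cite{PY} gave a $7/6$-approximation by matching cycles to outside vertices and grouping them into stars. Lemmas~\ref{lem:match} and~\ref{lem:cover} adapt that idea to cliques. Berman and Karpinski~\cite{BK} used local search to obtain $8/7$, and $6/7$ for maximum path cover. Adamaszek, Mnich, and Paluch~\cite{AMP} reached $8/7$ with a faster algorithm. Zhong~\cite{Zho} showed that neither $k$-Opt nor the $k$-improv search of~\cite{BK} has ratio below $11/10$ for any fixed $k$. Our upper bound, for a related local search, approaches exactly this value. The inapproximability bound of $535/534$ by Karpinski and Schmied~\cite{KS} was recently raised to $2639/2634$ by Liu, Spalding-Jamieson, and Zheng~\cite{LSZ}.

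\medskip\noindent
\textbf{Local search without short cycles.}
We search among subgraphs of maximum degree two that have no cycle of length at most $\ell$. Such a search is known to be an approximation scheme for the largest subgraph of this kind when $\ell=3$~\cite{BGJ,KN} and, by recent work of Noguchi and Terao~\cite{NT}, when $\ell=4$. We need large $\ell$. Our analysis uses three familiar devices: the path rotations of P\'osa~\cite{Pos}; exchanges that increase the overlap with a second solution, as in work on jump systems~\cite{KST}; and the fact that a bounded number of rounds of local changes in a bounded-degree graph has bounded dependencies, as in constant-time approximation algorithms~\cite{NO,PR}.

\section{Paths that are not cliques}

Let $b=L^*-n$ be the number of length-two steps in an optimal tour. Call a path \emph{complete} if its vertices form a clique. A path that is not complete will supply two vertices to our independent set, so we look first for a cover with few complete paths, regardless of how many paths it has in total. We say that a matching \emph{touches} a clique if it covers at least one of the clique's vertices.

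\begin{lemma}
\label{lem:match}
Suppose that the vertices of $G$ are partitioned into two or more cliques, no two of which have a clique as their union. In polynomial time we can find a matching of edges between different cliques that touches all but at most $b$ of the cliques.
\end{lemma}

\begin{proof}
We first show that the matching exists. Orient an optimal tour, and let $H$ consist of its length-one steps between different cliques. If $H$ is not the whole tour, it is a disjoint union of directed paths. Taking the first, third, fifth, \dots\ edges of each path gives a matching that covers the tail of every edge of $H$. The tour leaves every clique, so it leaves each untouched clique by a step of length two, and there are at most $b$ such cliques. If $H$ is the whole tour, then some clique has at least two vertices, since otherwise two consecutive cliques would have a clique as their union. Alternate edges of the tour cover all vertices except possibly one, which we may choose to lie in this clique, and then every clique is touched.

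To find the matching, keep only the edges between different cliques, and for each clique $K$ add $|K|-1$ new vertices adjacent to all of $K$. Using weighted matching, compute a matching that covers as many original vertices as possible. The matching of the previous paragraph extends to one that misses at most $b$ original vertices, so the computed matching also misses at most $b$. Discard its edges at new vertices. Each clique that is now untouched contained a missed vertex.
\end{proof}

\begin{lemma}
\label{lem:cover}
If $G$ is not a complete graph, then in polynomial time we can find a path cover of $G$ with at most $b$ complete paths.
\end{lemma}

\begin{proof}
We maintain a partition into cliques, initially single vertices. Merge pairs of cliques for as long as some pair has a clique as its union. At least two cliques remain, so Lemma~\ref{lem:match} provides a matching. Delete edges from it for as long as this leaves the set of touched cliques unchanged. Each remaining edge is then the only matching edge at one of its two cliques, so the touched cliques are grouped into disjoint stars. Cover each untouched clique by one path. It remains to cover the stars without using complete paths.

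Consider a star with center $K$ and leaves $K_1,\dots,K_r$, where $r\ge1$. The matching joins $K_i$ to a vertex $w_i\in K$, and these vertices are distinct. Let $W=K\setminus\{w_1,\dots,w_r\}$. For $i\ne j$ there is a path that runs through all of $K_i$, then $w_i$ and $w_j$, and then all of $K_j$. It contains two cliques of the partition, so it is not complete.

If $r$ is even, pair the leaves by paths of this form, and insert $W$ between $w_i$ and $w_j$ in one of them. If $r$ is odd and some set $K_i\cup\{w_i\}\cup W$ is not a clique, cover that set by one path and pair the other leaves. In the remaining case, every set $K_i\cup\{w_i\}\cup W$ is a clique. We then replace the $r+1$ cliques of the star by the $r$ cliques $K_1\cup\{w_1\}\cup W$ and $K_i\cup\{w_i\}$ for $i>1$, and start again from the new partition. Each restart reduces the number of cliques, so there are fewer than $n$ restarts.
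\end{proof}

\begin{theorem}
\label{thm:half}
There is a polynomial-time algorithm that finds, in any graph, a tour of length $L$ and an independent set of size $I$ with $L-L^*\le I/2$.
\end{theorem}

\begin{proof}
Complete graphs are trivial, so we may begin with the cover of Lemma~\ref{lem:cover}. We choose one or two \emph{terminals} in each path $P$. If the endpoints of $P$ are distinct and nonadjacent, they are its terminals. Otherwise $P$ has at most two vertices or closes into a cycle. In this case we choose any two nonadjacent vertices of $P$ if there are such vertices, and a single vertex if $P$ is complete. In all cases, each terminal is an endpoint of some path with the same vertex set as $P$.

Whenever terminals of two different paths are adjacent, we can therefore replace the two paths by one and choose terminals for it. The new path is complete only if both old paths were. When no replacement is possible, we have $p$ paths, of which $s\le b$ are complete, and their $I=2p-s$ terminals are independent. Concatenating the paths gives a tour of length
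\[
L\le n+p=n+\frac{s+I}{2}\le L^*+\frac I2 ,
\]
as required.
\end{proof}

To decide which of the two solutions to return, we use a bound that separates the two optima.

\begin{lemma}
\label{lem:sandwich}
In polynomial time we can compute a number $B(G)\ge n$ with $2\alpha\le B(G)\le L^*$.
\end{lemma}

\begin{proof}
Form the bipartite graph with vertices $v'$ and $v''$ for each vertex $v$ of $G$, and edges $u'v''$ and $v'u''$ for each edge $uv$. Let $\mu\le n$ be the size of its maximum matching, and set $B(G)=2n-\mu$. The length-one steps of an oriented optimal tour show that $\mu\ge n-b$, so $B(G)\le L^*$. The two copies of a maximum independent set of $G$ together form an independent set, which omits an endpoint of every matching edge. Hence $2\alpha\le 2n-\mu$.
\end{proof}

\begin{theorem}
\label{thm:paired}
There is a polynomial-time algorithm that takes a graph and a rational $\epsilon>0$, and returns either a tour of length at most $(1+\epsilon)L^*$ or an independent set of size at least $4\epsilon\alpha$.
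\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:half}. If $I\ge 2\epsilon B(G)$, then $I\ge4\epsilon\alpha$ and we output the independent set. If not, then $L\le L^*+\epsilon B(G)\le(1+\epsilon)L^*$ and we output the tour.
\end{proof}

\section{Ends of short paths}

We now look for a tour alone. Fix an integer $\ell\ge3$. Call a set $F$ of edges of $G$ \emph{feasible} if it has at most two edges at each vertex and contains no cycle of length at most $\ell$. Its components are long cycles and paths, where isolated vertices count as paths. A feasible set $F$ is \emph{$k$-optimal} if there is no larger feasible set $F'$ with $|F\sd F'|\le k$. Starting from the empty set, we can find a $k$-optimal set by at most $n$ improvements, in total time $n^{O(k)}$. Our algorithm does this for a suitable constant $k$, and then deletes one edge from each cycle.

For the analysis, let $O$ be the edge set of a path cover with the maximum number of edges. The \emph{overlap} of $F$ is $|F\cap O|$. We will not examine the $k$-optimal set directly. Instead we move it toward $O$ without changing its size, until few of its paths are short. The algorithm does not know $O$ and never performs these moves.

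The \emph{deficit} of a vertex is $d(v)=2-\deg_O(v)\ge0$, and the deficit of a path or vertex set is the sum of the deficits of its vertices. A path component $P$ of $F$ is \emph{short} if either $d(P)=0$ and $P$ has at most nine vertices, or $d(P)=1$ and $P$ has at most five vertices. A \emph{move} at $P$ is a set $X\subseteq F\cup O$ of at most $18$ edges such that:
\begin{enumerate}
\item all endpoints of edges of $X$ are within distance two of $P$ in $F\cup O$;
\item $F\sd X$ is feasible; and
\item $F\sd X$ either is larger than $F$, or has the same size and larger overlap.
\end{enumerate}

\begin{lemma}
\label{lem:move}
In any feasible set $F$, there is a move at every short path.
\end{lemma}

\begin{proof}
Let $P$ be a path component with $m\le9$ vertices at which there is no move. We show that $P$ is not short. Replacing $P$ by another path in $F\cup O$ with the same vertex set changes at most $16$ edges, and preserves size and feasibility. So no such path has more edges of $O$ than $P$ does. Call those with equally many, including $P$, \emph{arrangements}. A \emph{chord} of an arrangement $v_1\dots v_m$ is an edge of $O$ that is incident to $v_1$ or $v_m$ and is not an edge of the arrangement. We claim that every arrangement has the following property, and its mirror image at $v_m$:
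\begin{quote}
$(*)$ Every chord at $v_1$ has the form $v_1v_j$ with $3\le j\le m-1$. Moreover $v_{j-1}v_j\in O$, and the \emph{rotation} $v_{j-1}v_{j-2}\dots v_1v_jv_{j+1}\dots v_m$ is an arrangement.
\end{quote}

Let $v_1w$ be a chord, and suppose first that $w$ is outside $P$. Replace $P$ by the arrangement and add $v_1w$. This edge joins two components, so it creates no cycle. If $w$ had degree at most one in $F$, the result is a larger feasible set. If $w$ had degree two, then one of those two edges is not in $O$, and deleting it gives a feasible set of the original size with larger overlap. In both cases we have a move, which is impossible. Thus $w=v_j$ for some $j\ge3$. If $j=m$, the chord closes a cycle. Since $O$ is a forest, this cycle has an edge outside $O$, and deleting that edge leaves a path with more edges of $O$ than $P$. So $j\le m-1$. Finally, the rotation exchanges $v_{j-1}v_j$ for the edge $v_1v_j$ of $O$. It cannot gain an edge of $O$, so $v_{j-1}v_j\in O$. This proves~$(*)$.

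If $m=1$, then $(*)$ shows that $d(P)=2$ and we are done, so assume $m\ge2$. We next claim that if $v_1v_j$ and $v_mv_i$ are chords of the same arrangement, then $j<i$. By the mirror image of $(*)$, we have $2\le i\le m-2$, and the two neighbors of $v_i$ in $O$ are $v_{i+1}$ and $v_m$. This excludes $i=j$, since $v_1$ would be a third neighbor. If $i<j$, rotate using $v_1v_j$. In the new arrangement $v_mv_i$ is still a chord, but the vertex following $v_i$ in the direction of $v_m$ is now $v_{i-1}$. The mirror image of $(*)$ then makes $v_{i-1}$ a third neighbor of $v_i$ in $O$. This proves the claim.

Given an arrangement, let $a$ be the largest index for which $v_1v_a$ is a chord, or $a=1$ if there is no chord at $v_1$. Let $A=\{v_1,\dots,v_a\}$, and define a suffix $A'$ symmetrically from the chords at $v_m$. The sets $A$ and $A'$ are disjoint: this follows from the claim if both ends have chords, from $(*)$ if only one does, and from $m\ge2$ if neither does. Choose an arrangement that maximizes $|A|+|A'|$.

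Suppose that $d(A)=0$. Then $v_1$ has two edges in $O$, at least one of which is a chord, so $a\ge3$. Rotating with $v_1v_a$ leaves positions $a$ through $m$ unchanged, and therefore leaves $A'$ unchanged. By maximality, the new endpoint $v_{a-1}$ has no chord to a position beyond $a$. Thus all neighbors in $O$ of both $v_1$ and $v_{a-1}$ lie in $A$. Each of these two vertices has $v_a$ as one neighbor in $O$. Let their other neighbors be $x$ and $y$ respectively. The walk
\[
x,\ v_1,\ v_a,\ v_{a-1},\ y
\]
lies in the forest $O$ and never immediately retraces an edge, so its five vertices are distinct. Hence $|A|\ge5$. In the same way, $d(A')=0$ implies $|A'|\ge5$.

If $d(P)=0$, both conclusions apply and $m\ge10$. If $d(P)=1$, at least one applies and $m\ge6$. So $P$ is not short.
\end{proof}

A move that only increases the overlap need not preserve $k$-optimality. However, a bounded number of rounds of such moves suffices to remove most short paths, and an improvement found after these rounds can be traced back to a small improvement of the original set.

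\begin{lemma}
\label{lem:rounds}
For every $\ell$ there is a constant $k$ such that, if $F_0$ is $k$-optimal, then some feasible set of size $|F_0|$ has at most $|O|/\ell$ short paths.
\end{lemma}

\begin{proof}
Set
\[
D=\ell+20,\qquad T=\ell\cdot4^{D+1},\qquad k=18\,T\cdot4^{TD+1}.
\]
We may assume that $O$ is nonempty, for otherwise no path is short. All edge sets below are subsets of $H=F_0\cup O$, and all distances are measured in $H$. This graph has maximum degree at most four, so a ball of radius $r$ has fewer than $4^{r+1}$ vertices.

For a move $X$ at a short path, choose any vertex of the path as its \emph{center}. All endpoints of edges of $X$ are within distance $10$ of the center. The \emph{zone} of $X$ is the set of edges of $H$ with an endpoint within distance $\ell+10$ of the center. A move whose center is farther than $D$ from that of $X$ contains no edge of this zone. We use the following observation twice.
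\begin{quote}
$(**)$ If $F$, $F\sd X$, and $F'$ are feasible, and $F'$ agrees with $F$ on the zone of $X$, then $F'\sd X$ is feasible. Also, $X$ changes the size and overlap of $F'$ by the same amounts as those of $F$.
\end{quote}
Indeed, three edges at one vertex of $F'\sd X$, or a cycle of length at most $\ell$ in it, would have to include an edge of $X$. They would then lie entirely in the zone, and so would also occur in $F\sd X$. The second assertion holds because $X$ is contained in its zone.

Starting from $F_0$, perform rounds of the following kind for as long as there are more than $|O|/\ell$ short paths. Use Lemma~\ref{lem:move} to choose one move at each short path. These moves have distinct centers, so we can greedily select at least a $4^{-(D+1)}$ fraction of them whose centers are pairwise farther apart than $D$. Apply the selected moves one after another. By $(**)$, each preserves feasibility and has its intended effect on size and overlap. Halt the whole process as soon as a move increases the size. A round that ends without halting increases the overlap by more than $|O|/T$, so at most $T$ rounds are begun. If the size never increases, the final set is the one we want.

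Suppose instead that a move $X$ increases the size. Let $S$ be the smallest collection of applied moves that contains $X$ and that contains, along with each member $Y$, every earlier move whose center is within distance $D$ of the center of $Y$. Each such earlier move belongs to a strictly earlier round than $Y$. Therefore all centers of moves in $S$ are within distance $TD$ of the center of $X$. A vertex is the center of at most one move per round, so $|S|\le T\cdot4^{TD+1}$.

Now return to $F_0$ and replay only the moves of $S$, as symmetric differences, in their original order. Just before a move $Y\in S$ is applied, the replay agrees with the original process on the zone of $Y$, because every earlier move that meets this zone belongs to $S$. By induction and $(**)$, the replay stays feasible, and each move changes the size by the same amount as before. It ends with a feasible set that is larger than $F_0$ and differs from it in at most $18|S|\le k$ edges. This contradicts the $k$-optimality of $F_0$.
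\end{proof}

\begin{theorem}
\label{thm:cover}
For every fixed $\delta>0$, there is a polynomial-time algorithm that finds a path cover with at least $9/10-\delta$ times the maximum possible number of edges.
\end{theorem}

\begin{proof}
Choose $\ell\ge\max(3,2/\delta)$, take $k$ from Lemma~\ref{lem:rounds}, and compute a $k$-optimal set $F_0$. Let $F$ be the set of the same size given by that lemma. Every path component $P$ of $F$ that is not short satisfies
\[
1\le\sum_{v\in P}\left(\frac{d(v)}2+\frac{\deg_O(v)}{20}\right).
\]
This is immediate if $d(P)\ge2$. If $d(P)=1$, the degrees in $O$ sum to at least $11$, and if $d(P)=0$ they sum to at least $20$. The summands are nonnegative, and their total over all vertices of $G$ is $(n-|O|)+|O|/10$. Since $F$ has exactly $n-|F|$ path components,
\[
n-|F|\le n-|O|+\frac{|O|}{10}+\frac{|O|}{\ell}.
\]
Thus $|F_0|=|F|\ge(9/10-1/\ell)|O|$. Deleting an edge from each cycle of $F_0$ loses at most a $1/\ell$ fraction of its edges, and leaves a path cover with at least $(9/10-2/\ell)|O|$ edges.
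\end{proof}

\begin{theorem}
\label{thm:tsp}
For every fixed $\delta>0$, the $(1,2)$-TSP can be approximated in polynomial time to within a factor of $11/10+\delta$.
\end{theorem}

\begin{proof}
An optimal tour has $2n-L^*$ steps of length one. After at most one of them is deleted they form a path cover, so $2n-|O|\le L^*+1$. Apply Theorem~\ref{thm:cover} with $\delta/2$ and concatenate the resulting paths. Because $|O|\le n\le L^*$, this tour has length at most
\[
2n-\left(\frac9{10}-\frac\delta2\right)|O|
\le L^*+1+\left(\frac1{10}+\frac\delta2\right)L^*.
\]
This proves the bound for $n\ge2/\delta$. Smaller instances can be solved by exhaustive search.
\end{proof}

\section{Hardness of the paired problem}

To defeat an $(\epsilon,\rho)$-algorithm we encode one Boolean formula twice in the same graph. A part containing a $\Theta(\epsilon)$ fraction of the vertices is hard for the TSP. The rest is easy for the TSP but hard for independent set. The easily found independent sets are then essentially confined to the small part. We use two known gap reductions from SAT.

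\medskip\noindent
\textbf{Tours}~\cite{LSZ}.
For every $0<\beta<5/2634$, a formula can be mapped in polynomial time to a graph $G_1$ and an integer $t$, such that $L^*(G_1)\le t$ if the formula is satisfiable and $L^*(G_1)>(1+\beta)t$ if it is not.

\medskip\noindent
\textbf{Independent sets}~\cite{DKKMS,KMS1,KMS2}.
Let $\kappa=1-1/\sqrt2$. For every $\eta>0$, a formula can be mapped in polynomial time to a graph $G_2$ with $h$ vertices, such that $\alpha(G_2)\ge(\kappa-\eta)h$ if the formula is satisfiable and $\alpha(G_2)\le\eta h$ if it is not. This is a consequence of the 2-to-2 Games Theorem.

\begin{theorem}
\label{thm:hard}
Let $\epsilon>0$ and $\rho$ be constants with $1\le\rho\le 1/(900\epsilon)-1$. Unless \PNP, there is no $(\epsilon,\rho)$-algorithm.
\end{theorem}

\begin{proof}
Since $2\kappa\cdot5/2634>1/900$ and $2\kappa<1$, we can fix $\beta<5/2634$ with $\rho<2\kappa(\beta/\epsilon-1)$. Choose positive integers $q$ and $r$ whose ratio $x=r/q$ satisfies $\rho/(2\kappa)<x<\beta/\epsilon-1$. For a sufficiently small constant $\eta>0$, we then have
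\begin{equation}
\label{eq:gaps}
(1+\epsilon)(1+\eta)(1+x)<1+x+\beta
\qquad\text{and}\qquad
\frac{(\kappa-\eta)x}{\rho}>\frac12+\eta x .
\end{equation}

Given a formula, construct $G_1$, $t$, and $G_2$. We first dispose of some cases in which satisfiability can be decided directly. If $B(G_1)>t$, the formula is unsatisfiable by Lemma~\ref{lem:sandwich}. So we may assume that $G_1$ has at most $t$ vertices and that $\alpha(G_1)\le t/2$. We may also assume that $t\ge1/\eta$, since otherwise we can solve $G_1$ exhaustively. Next, cover $G_2$ by paths, starting from single vertices and joining two paths whenever they have adjacent endpoints. Choosing one endpoint of each final path gives an independent set, so if there are more than $\eta h$ paths the formula is satisfiable. We may therefore assume that there are at most $\eta h$.

Let $G$ be the disjoint union of $qh$ copies of $G_1$ and $rt$ copies of $G_2$, and let $N=qht$. The copies of $G_2$ have $xN$ vertices in all.

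Suppose that the formula is satisfiable. Open an optimal tour in each copy of $G_1$, and concatenate these with the paths in the copies of $G_2$. This shows that
\[
L^*(G)\le qh(t+1)+(1+\eta)xN\le(1+\eta)(1+x)N.
\]
Also $\alpha(G)\ge(\kappa-\eta)xN$. By~\eqref{eq:gaps}, an $(\epsilon,\rho)$-algorithm must return either a tour shorter than $(1+x+\beta)N$ or an independent set larger than $(1/2+\eta x)N$.

If the formula is unsatisfiable, neither exists. Summing over the copies gives $\alpha(G)\le(1/2+\eta x)N$. In any oriented tour of $G$, the steps that start in a given copy of $G_1$ have total length at least $L^*(G_1)$. The reason is that skipping all vertices outside the copy replaces each step that leaves it, which has length two, by a step of length at most two. All other steps have length at least one, so $L^*(G)>(1+\beta)N+xN$. The output of the algorithm therefore decides satisfiability.
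\end{proof}

The earlier tour gap $\beta<1/534$ of~\cite{KS} gives the same theorem with $912$ in place of $900$. The proof also applies to algorithms that return both a tour and an independent set without saying which one is good. A variation shows that Theorem~\ref{thm:paired} has the right exponent when $\epsilon$ is polynomially small.

\begin{theorem}
Let $0<c'<c<1$ be constants. Unless \PNP, there is no $(n^{-c},n^{c'})$-algorithm.
\end{theorem}

\begin{proof}
Fix $0<\beta<5/2634$ and $0<\eta<\min(1-c,\,c-c')$. Construct $G_1$ and $t$ as before. We may again assume that $G_1$ has at most $t$ vertices and that $t$ exceeds any desired constant, in particular $4/\beta$. For $G_2$ use the reduction of Zuckerman~\cite{Zuc}, which gives an $h$-vertex graph with $\alpha(G_2)\ge h^{1-\eta}$ for satisfiable formulas and $\alpha(G_2)\le h^\eta$ for unsatisfiable ones. Lexicographic powers preserve this gap, so with a polynomial increase in size we may assume that $h^{1-c}\ge t$. As before, we may assume that $G_2$ has a cover by at most $h^\eta$ paths.

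Let $G$ be the disjoint union of $G_2$ and $z=\lceil 8h^{1-c}/(\beta t)\rceil$ copies of $G_1$, and let $N=zt$. Then $8h^{1-c}/\beta\le N=O(h^{1-c})$, and $G$ has between $h$ and $2h$ vertices. For an unsatisfiable formula, $L^*(G)>(1+\beta)N+h$ and $\alpha(G)\le N+h^\eta=O(h^{1-c})$.

For a satisfiable formula, $L^*(G)\le(1+\beta/4)N+h+h^\eta\le3h$. The algorithm then returns either a tour of length at most
\[
(1+\beta/4)N+h+4h^{1-c}<(1+\beta)N+h,
\]
or an independent set of size at least $h^{1-\eta}/(2h)^{c'}$. Since $1-\eta-c'>1-c$, for large $h$ either output distinguishes the two cases.
\end{proof}

\raggedright
\begin{thebibliography}{99}

\bibitem{AMP}
A.~Adamaszek, M.~Mnich, and K.~Paluch.
New approximation algorithms for $(1,2)$-TSP.
In \emph{Proc. ICALP}, pages 9:1--9:14, 2018.

\bibitem{BK}
P.~Berman and M.~Karpinski.
$8/7$-approximation algorithm for $(1,2)$-TSP.
In \emph{Proc. SODA}, 2006. Also ECCC TR05-069.

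\bibitem{BGJ}
M.~Bosch-Calvo, F.~Grandoni, and A.~Jabal Ameli.
A PTAS for triangle-free 2-matching.
arXiv:2311.11869, 2023.

\bibitem{DKKMS}
I.~Dinur, S.~Khot, G.~Kindler, D.~Minzer, and M.~Safra.
Towards a proof of the 2-to-1 games conjecture?
In \emph{Proc. STOC}, 2018.

\bibitem{Epp}
D.~Eppstein.
Paired approximation problems and incompatible inapproximabilities.
In \emph{Proc. SODA}, 2010. arXiv:0909.1870.

\bibitem{Fom}
F.~V. Fomin, P.~A. Golovach, N.~Jedli\v{c}kov\'a, J.~Kratochv\'{\i}l, D.~Sagunov, and K.~Simonov.
Path cover, Hamiltonicity, and independence number: an FPT perspective.
In \emph{Proc. STOC}, 2026. arXiv:2403.05943.

\bibitem{KS}
M.~Karpinski and R.~Schmied.
On approximation lower bounds for TSP with bounded metrics.
arXiv:1201.5821, 2012.

\bibitem{KMS1}
S.~Khot, D.~Minzer, and M.~Safra.
On independent sets, 2-to-2 games, and Grassmann graphs.
In \emph{Proc. STOC}, 2017.

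\bibitem{KMS2}
S.~Khot, D.~Minzer, and M.~Safra.
Pseudorandom sets in Grassmann graph have near-perfect expansion.
In \emph{Proc. FOCS}, 2018.

\bibitem{KN}
Y.~Kobayashi and T.~Noguchi.
Validating a PTAS for triangle-free 2-matching via a simple decomposition theorem.
arXiv:2410.17508, 2024.

\bibitem{KST}
Y.~Kobayashi, J.~Szab\'o, and K.~Takazawa.
A proof of Cunningham's conjecture on restricted subgraphs and jump systems.
\emph{J. Combin. Theory Ser. B}, 102, 2012.

\bibitem{LSZ}
P.~Liu, J.~Spalding-Jamieson, and D.~W. Zheng.
Improved approximation and hardness bounds for $\beta$-TSP.
arXiv:2611.09421, 2026.

\bibitem{NO}
H.~N. Nguyen and K.~Onak.
Constant-time approximation algorithms via local improvements.
In \emph{Proc. FOCS}, 2008.

\bibitem{NT}
T.~Noguchi and T.~Terao.
A PTAS for square-free 2-matching.
arXiv:2612.02081, 2026.

\bibitem{PY}
C.~H. Papadimitriou and M.~Yannakakis.
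The traveling salesman problem with distances one and two.
\emph{Math. Oper. Res.}, 18(1):1--11, 1993.

\bibitem{PR}
M.~Parnas and D.~Ron.
Approximating the minimum vertex cover in sublinear time and a connection to distributed algorithms.
\emph{Theoret. Comput. Sci.}, 381, 2007.

\bibitem{Pos}
L.~P\'osa.
Hamiltonian circuits in random graphs.
\emph{Discrete Math.}, 14:359--364, 1976.

\bibitem{Zho}
X.~Zhong.
On the approximation ratio of the $k$-Opt and Lin--Kernighan algorithm.
arXiv:1909.12755.

\bibitem{Zuc}
D.~Zuckerman.
Linear degree extractors and the inapproximability of max clique and chromatic number.
In \emph{Proc. STOC}, 2006.

\end{thebibliography}
\end{document}
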